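\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quests}[thm]{Questions}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bS}{\mathbf S}
\renewcommand{\P}{\mathbf P}
\newcommand{\oo}{\bar\omega}
\newcommand{\sO}{\mathcal O}
\newcommand{\Nr}{\mathrm N}
\newcommand{\Pic}{\mathrm{Pic}}

\title{The maximal level of function fields over $\R$ and $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the largest level of a nonreal function field in $n$ variables, over $\R$ and over $\Q$, for a set of integers $n$ of positive lower density. For every other $n\geq 3$, we compute it up to a factor of $2$. We also show that $-1$ is a sum of $4$ squares in the function field of any surface over a number field, as soon as it is a sum of squares. Nonnegative polynomials in two and three variables over $\Q$ are therefore sums of $7$ and $8$ squares of rational functions.
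\end{abstract}

\maketitle

\section{Introduction}

This article is about the number of squares needed to write $-1$ in a function field. A field $K$ is \emph{nonreal} if $-1$ is a sum of squares in $K$. The least number of terms in such a sum is the \emph{level} $s(K)$, and it is a power of $2$ by \cite{Pf65}. For $k\in\{\R,\Q\}$, we define $s_n(k)$ to be the largest level of a nonreal finitely generated extension of $k$ of transcendence degree $n$. We obtain the exact value of $s_n(k)$ for infinitely many $n$ (see \S\ref{introreal}), settle the case of surfaces over number fields (see \S\ref{introQ}), and draw consequences for Hilbert's 17th problem over $\Q$ (see \S\ref{intro17}).

\subsection{Maximal levels in high dimension}\label{introreal}

Pfister \cite{Pf67} proved that $s_n(\R)\leq 2^n$. Equality holds for $n\leq 2$, the case of surfaces being a consequence of \cite{CEP}. Whether it holds for all $n$ is \cite[Question 7.2]{BW}. In that article, Benoist and Wittenberg use Wu relations to gain a factor of $2$ under geometric hypotheses, such as uniruledness in even dimension. The best lower bound they record is the largest power of $2$ not exceeding $n+2$ \cite[Proposition 7.18]{BW}. Over $\Q$, one has $s_n(\Q)\leq 2^{n+1}$ for $n\geq 2$, by work of Colliot-Th\'el\`ene and Jannsen \cite{CTJ,Ja} that relies on the Milnor conjecture \cite{Vo}.

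Our main result identifies $s_n(k)$ in about the first third of each dyadic interval.

\begin{thm}[Theorem \ref{exact}]\label{main}
Let $j\geq 1$ and $n>2^j$ be integers.
\begin{enumerate}
\item[(i)] If $3n+1<2^{j+2}$, then $s_n(\R)=2^{j+1}$.
\item[(ii)] If $3n+3<2^{j+2}$, then $s_n(\Q)=2^{j+1}$.
\end{enumerate}
\end{thm}

For instance, $s_9(\R)=s_{10}(\R)=16$, and $s_n(\R)=s_n(\Q)=32$ for $17\leq n\leq 20$. We do not determine $s_n(k)$ for all $n$. For the remaining $n\geq 3$, we prove only that it is one of two consecutive powers of $2$ (see Theorem \ref{exact}). This is enough to answer \cite[Question 7.2]{BW} negatively for all $n\geq 4$. It does not decide the case $n=3$.

\subsection{Function fields over number fields in low dimension}\label{introQ}

Nonreal number fields have level at most $4$, and so do nonreal function fields of curves over them, by Colliot-Th\'el\`ene \cite{CT}. Thus $s_0(\Q)=s_1(\Q)=4$. For surfaces, the general bound is $8$, and Jannsen and Sujatha \cite{JS} lowered it to $4$ for a large class of surfaces. We show that no hypothesis on the surface is needed, and we also treat fourfolds.

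\begin{thm}[Theorems \ref{surfaces} and \ref{low}]\label{mainQ}
One has $s_2(\Q)=4$ and $s_4(\Q)=8$.
\end{thm}

\subsection{Applications to sums of squares}\label{intro17}

The \emph{Pythagoras number} $p(K)$ is the least $p$ such that all sums of squares in $K$ are sums of $p$ squares. In transcendence degree $1$ over $\Q$, the optimal bound is $5$ (Pourchet \cite{Po} for $\Q(t)$, and Benoist \cite{Be} in general). In transcendence degrees $2$ and $3$, the bounds of \cite{CTJ,Ja} are $8$ and $16$. As pointed out in \cite[\S 1.1]{Be}, their optimality was not known.

\begin{thm}[Corollary \ref{pyth}]
One has $p(K)\leq 7$ for every finitely generated field $K$ of transcendence degree $2$ over $\Q$. Moreover, $p(\Q(x,y,z))\leq 8$.
\end{thm}

\subsection{Proving the theorems}

Our upper bounds come from a descent argument. We fiber a variety over $(\P^1)^n$ and solve a quadratic equation continuously along the real torus $\P^1(\R)^n$. This gives an algebraic solution over a finite cover that has a distinguished real sheet. A function on the cover that is negative on this sheet only has a negative norm $-c$. Knebusch's norm principle then gives a solution over the original field, in which $c$ appears as a new coefficient. The same procedure applied to $c$ removes one variable at the cost of two squares.

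The ingredients of this argument are classical. Separating real components by approximation appears in \cite{Br}. The continuous solution used in the induction is the Fej\'er--Riesz factorization. The $2$-adic step follows Pourchet \cite{Po}.

Our lower bounds come from the nonvanishing of a high power of the Galois cohomology class $\oo$, the obstruction studied in \cite[\S 5]{BW}. The idea of separating off a real component that is a product of projective spaces is taken from \cite[Lemma 5.3 and Theorem 5.4]{BW}, where it yields almost complex manifolds. We make it algebraic by using Godeaux--Serre quotients.

\subsection{Organization of the text}

Section \ref{secnash} introduces the covers just mentioned, which we call Nash extensions. Section \ref{secnorm} constructs negative norms that are short sums of squares up to sign. The upper bounds are proved in Section \ref{secupper} and the lower bounds in Section \ref{seclower}. They are combined in Section \ref{secmax}.

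\subsection{Notation and conventions}

Throughout, $k$ is $\R$ or $\Q$, and $G=\mathrm{Gal}(\C/\R)$. Varieties need not be geometrically connected. A nonreal finitely generated extension of $k$ is the function field of an integral smooth projective variety $X$ over $k$. Such an $X$ has no real point, since a smooth real point would give an ordering of $k(X)$.

We write $D_F(m)$ for the set of nonzero sums of $m$ squares in a field $F$. The nonzero values of a Pfister form are a group \cite[Chapter X, \S 1]{Lam}. In particular, $D_F(m)$ is stable under multiplication by $D_F(2)$ when $m$ is even. Since an isotropic form is universal, Knebusch's norm principle \cite[Chapter VII, Theorem 5.1]{Lam} implies the following statement.
\begin{equation}\label{NP}
\parbox{0.85\textwidth}{\emph{Let $\psi$ be a Pfister form over a field $K$ of characteristic $0$, and let $L$ be a finite \'etale $K$-algebra. If $\psi$ is isotropic over every factor of $L$, then $\psi$ represents $\Nr_{L/K}(\xi)$ over $K$ for all $\xi\in L^*$.}}
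\end{equation}

For $n\geq 1$, we set
$$B_n=(\P^1_k\setminus\{1+t^2=0\})^n,\qquad A_n=\sO(B_n),\qquad F_n=k(t_1,\dots,t_n).$$
The variety $B_n$ is smooth and affine, with function field $F_n$. Its real locus is the compact connected torus $T^n=\P^1(\R)^n$. If $Y\to B_n$ is a finite morphism, $Y_T\subset Y(\C)$ denotes the inverse image of $T^n$. This compact set is stable under $G$.

\section{Nash extensions}\label{secnash}

\subsection{Approximation}

\begin{lem}\label{approx}
Let $Y\to B_n$ be finite. Every continuous function $\varphi\colon Y_T\to\C$ with $\varphi(\bar x)=\overline{\varphi(x)}$ is a uniform limit of elements of $\sO(Y)$.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$. For $b\in T^n$, the Chinese remainder theorem gives $f_b\in\sO(Y_\R)$ equal to $\varphi$ on the finite fiber above $b$. By properness, $|f_b-\varphi|<\varepsilon$ above a neighborhood of $b$ in $T^n$. Finitely many of these neighborhoods cover $T^n$. If $(\chi_b)$ is a subordinate partition of unity, then $|\sum\chi_bf_b-\varphi|<\varepsilon$ on $Y_T$. By the Stone--Weierstrass theorem, we may replace the $\chi_b$ with elements of $A_n\otimes_k\R$ and keep this inequality. It remains to approximate finitely many real coefficients by elements of $k$.
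\end{proof}

\subsection{From continuous sections to algebraic points}

Let $F'$ be a finite field extension of $F_n$, and let $B'$ be the normalization of $B_n$ in $F'$. We call $F'$ a \emph{Nash extension} of $F_n$ if $B'(\R)\to T^n$ has a continuous section $\nu$ along which $B'\to B_n$ is \'etale.

\begin{lem}\label{section}
Let $M$ be a quasi-projective variety over $k$, and let $M\to B_n$ be a morphism. Assume that $M(\R)\to T^n$ has a continuous section along which $M\to B_n$ is smooth. Then the generic fiber of $M\to B_n$ has a point over a Nash extension of $F_n$.
\end{lem}

\begin{proof}
We may shrink $M$ so that it is smooth over $B_n$. We may also assume that $M$ is affine. Indeed, if forms $h_i$ of the same positive degree define the boundary of $M$ in a projective closure, then $\{\sum h_i^2\neq 0\}$ is an affine open subset of $M$ containing $M(\R)$. Embed $M$ as a closed subvariety of $\mathbf A^r\times B_n$, and view the section as a map $\sigma\colon T^n\to\R^r$.

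Choose $p\in A_n^r$ uniformly close to $\sigma$, and set $\delta(x,b)=\sum_i(x_i-p_i(b))^2$. By the tubular neighborhood theorem and the compactness of $T^n$, the function $\delta$ has a unique minimum $\nu(b)$ on each fiber $M_b(\R)$. This minimum is nondegenerate and depends continuously on $b$. Let $Z\subset M$ be the zero scheme of $d\delta\in\Omega^1_{M/B_n}$. By nondegeneracy, $Z\to B_n$ is \'etale along $\nu$.

As $T^n$ is connected, the image of $\nu$ lies in one connected component $Z'$ of the \'etale locus. By Zariski's main theorem, $Z'$ is an open subset of the normalization of $B_n$ in $k(Z')$. Hence $k(Z')$ is the required Nash extension.
\end{proof}

\subsection{Two examples}

\begin{lem}\label{sqrt}
Let $Y\to B_n$ be finite and surjective, with $Y$ integral of function field $K$. Let $g\in\sO(Y)$ satisfy $|g-1|\leq\frac12$ on $Y_T$. Then $g$ is a square in $K\otimes_{F_n}F'$ for some Nash extension $F'$ of $F_n$.
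\end{lem}

\begin{proof}
The characteristic polynomial $P$ of $g$ for the extension $K/F_n$ lies in $A_n[y]$, because $A_n$ is normal. For $b$ in a dense subset of $T^n$, the roots of $P_b$ are values of $g$ on $Y_T$. By continuity, the roots of $P_b$ lie in the disc $|y-1|\leq\frac12$ for all $b\in T^n$.

Let $M$ be the $B_n$-scheme of solutions of $z^2=y$ in the free $A_n$-algebra $A_n[y]/(P)$. The differential of this equation is multiplication by $2z$, so $M\to B_n$ is \'etale wherever $z$ is invertible. The holomorphic functional calculus, applied to the principal square root, gives invertible solutions $z_b\in\R[y]/(P_b)$ that depend continuously on $b\in T^n$. By Lemma \ref{section}, the element $y$ is a square in $F'[y]/(P)$ for some Nash extension $F'$. Now send $y$ to $g$.
\end{proof}

\begin{lem}\label{spectral}
Let $c\in A_{n+1}$ be positive on $T^{n+1}$. Then $c$ is a sum of two squares in $F'(t_{n+1})$ for some Nash extension $F'$ of $F_n$.
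\end{lem}

\begin{proof}
Put $t=t_{n+1}$ and write $c=P/(1+t^2)^e$, with $P\in A_n[t]$ of degree at most $2e$. The coefficient $a$ of $t^{2e}$ in $P$ is the value of $c$ at $t=\infty$, so it is positive on $T^n$. Let $M$ be the $B_n$-scheme of pairs of polynomials $(U,V)$ with
$$\deg U\leq e,\qquad\deg V<e,\qquad U^2+V^2=P.$$
For $b\in T^n$, the polynomial $P_b$ has no real root. Define real polynomials $U_b$ and $V_b$ by
$$U_b+iV_b=\sqrt{a(b)}\prod_{\mathrm{Im}(\theta)>0}(t-\theta),$$
where $\theta$ runs over the roots of $P_b$, counted with multiplicity. This is a continuous section of $M(\R)\to T^n$.

The polynomials $U_b\pm iV_b$ have no common root. Hence $U_b$ and $V_b$ are coprime, and $\deg U_b=e$. The differential $(\dot U,\dot V)\mapsto 2(U_b\dot U+V_b\dot V)$ is therefore injective: on its kernel, $U_b$ divides $\dot V$, which forces $\dot V=0$ and then $\dot U=0$. Its source and target both have dimension $2e+1$, so $M\to B_n$ is \'etale along the section. We conclude by Lemma \ref{section}, as $(1+t^2)^e$ is a sum of two squares.
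\end{proof}

\section{Negative norms}\label{secnorm}

\subsection{Separating the distinguished sheet}

Let $F'$ be a Nash extension of $F_n$, with $B'$ and $\nu$ as above. The subset $\nu(T^n)$ of $B'_T$ is compact. It is also open, because $B'(\C)\to B_n(\C)$ is a local homeomorphism along it. The function $\varphi\colon B'_T\to\{\pm1\}$ that equals $-1$ exactly on $\nu(T^n)$ is thus continuous. We say that $\xi\in\sO(B')$ is \emph{separating} if $|\xi-\varphi|<\frac12$ on $B'_T$. Separating functions exist by Lemma \ref{approx}.

\begin{lem}\label{negative}
If $\xi$ is separating, then $\Nr_{F'/F_n}(\xi)\in A_n$ is negative on $T^n$.
\end{lem}

\begin{proof}
The norm lies in $A_n$ because $A_n$ is normal. Set $d=[F':F_n]$. For $b$ in a dense subset of $T^n$, its value at $b$ is the product of the values of $\xi$ at the $d$ complex points above $b$. All the factors have modulus greater than $\frac12$. The point $\nu(b)$ contributes a negative factor. The other real points, and the pairs of conjugate points, contribute positive factors. Hence the norm is at most $-2^{-d}$ on a dense subset of $T^n$, and therefore everywhere on $T^n$.
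\end{proof}

\subsection{Counting squares}

Set $m_n=2n$ if $k=\R$, and $m_n=2n+2$ if $k=\Q$.

\begin{prop}\label{short}
For every Nash extension $F'$ of $F_n$, there exists $\xi\in F'^*$ such that $-\Nr_{F'/F_n}(\xi)\in D_{F_n}(m_n)$.
\end{prop}

\begin{proof}
We argue by induction on $n$.

\smallskip\noindent\emph{Case 1: $n=1$ and $k=\R$.} Any separating $\xi$ works, because a positive function in $\R(t)$ is a sum of two squares.

\smallskip\noindent\emph{Case 2: $n=1$ and $k=\Q$.} Let $E\subset\sO(B')$ be a finite-dimensional $\Q$-subspace that contains $1$ and a separating function $\xi_0$. The norm is a polynomial map on $E$ with coefficients in $A_1$. Hence, for some $e\geq 1$, the formula
$$P_\xi=(1+t^2)^e\,\Nr_{F'/F_1}(\xi)$$
defines a polynomial map from $E$ to the space of polynomials of degree at most $2e$. We view these polynomials as binary forms of degree $2e$.

Consider the condition that such a form has no zero in $\P^1(\Lambda)$, for any extension $\Lambda/\Q_2$ of odd degree at most $2e$. There are finitely many such $\Lambda$, and each $\P^1(\Lambda)$ is compact, so this condition is $2$-adically open. It is satisfied by $P_1=(1+t^2)^e$, since $-1$ is not a square in $\Q_2$. By weak approximation, we can choose $\xi\in E$ close to $\xi_0$ at the real place and close to $1$ at the $2$-adic place. Then $\xi$ is separating and $P_\xi$ satisfies the condition.

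Let $Q$ be a monic irreducible factor of $P_\xi$. The number field $L=\Q[t]/(Q)$ has no real place, by Lemma \ref{negative}, and its dyadic completions have even degree. So $\langle1,1,1,1\rangle$ is isotropic over all completions of $L$, and hence over $L$ by the Hasse--Minkowski theorem. As $Q$ is a norm from $L(t)$ to $\Q(t)$, it is a sum of four squares in $\Q(t)$, by \eqref{NP}. The leading coefficient of $-P_\xi$ is a positive rational number, and is also a sum of four squares. It follows that $-\Nr_{F'/F_1}(\xi)\in D_{F_1}(4)$.

\smallskip\noindent\emph{Case 3: $n\geq 2$.} Let $\xi$ be separating, and set $c=-\Nr_{F'/F_n}(\xi)$. By Lemmas \ref{negative} and \ref{spectral}, there is a Nash extension $F''$ of $F_{n-1}$ such that the Pfister form $\langle1,1,-c,-c\rangle$ is isotropic over $F''(t_n)=F_n\otimes_{F_{n-1}}F''$. By induction, there is $c'\in D_{F_{n-1}}(m_{n-1})$ such that $-c'$ is a norm from $F''$. By \eqref{NP}, this Pfister form represents $-c'$ over $F_n$. We can therefore write
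$$c\,(w_1^2+w_2^2)=z_1^2+z_2^2+c'$$
with $w_i,z_i\in F_n$. The right-hand side is nonzero because $F_n$ is real. Since $m_{n-1}$ is even, dividing by $w_1^2+w_2^2$ shows that $c$ is a sum of $2+m_{n-1}=m_n$ squares.
\end{proof}

Combining Proposition \ref{short} with \eqref{NP} yields the descent statement that we shall use.

\begin{cor}\label{descent}
Let $K$ be an extension of $F_n$ and let $\psi$ be a Pfister form over $K$. Assume that, for some Nash extension $F'$ of $F_n$, the form $\psi$ is isotropic over every factor of $K\otimes_{F_n}F'$. Then $\psi$ represents $-c$ over $K$, for some $c\in D_{F_n}(m_n)$.
\end{cor}

\section{Upper bounds}\label{secupper}

\subsection{Varieties of any dimension}

\begin{lem}\label{finite}
Let $K$ be a nonreal finitely generated extension of $k$ of transcendence degree $n\geq 1$. There is a finite surjective morphism $Y\to B_n$, where $Y$ is an integral variety with function field $K$ and $Y(\R)=\varnothing$.
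\end{lem}

\begin{proof}
Let $X$ be a smooth projective model of $K$, let $H$ be very ample on $X$, and set $E=H^0(X,H^{\otimes n})$. Vanishing on a given positive-dimensional subvariety of $X_{\bar k}$ imposes at least $n+1$ linear conditions on $E\otimes_k\bar k$. If $s_1,\dots,s_n$ have infinitely many common zeros, then some $s_i$ vanishes on a positive-dimensional component of $\{s_1=\dots=s_{i-1}=0\}$. So such $n$-tuples form a subset of codimension at least $n+1$.

As $(\P^1)^n$ has dimension $n$, a general choice of $(s_i,s'_i)_{1\leq i\leq n}\in E^{2n}$ has the following property: for every geometric point $([b_i:b_i'])_i$ of $(\P^1)^n$, the sections $b_i's_i-b_is_i'$ have finitely many common zeros. The closure in $X\times(\P^1)^n$ of the graph of $(s_i/s_i')_i$ is then finite over $(\P^1)^n$. It surjects onto $(\P^1)^n$ for dimension reasons. Let $Y$ be its part above $B_n$. It has no real point because it maps to $X$.
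\end{proof}

\begin{thm}\label{upper}
For $n\geq 1$, one has $s_n(\R)\leq 3n+1$ and $s_n(\Q)\leq 3n+3$.
\end{thm}

\begin{proof}
Let $K$ and $Y\to B_n$ be as in Lemma \ref{finite}. The group $G$ acts freely on $Y_T$. The quotient is a compact semialgebraic set of dimension at most $n$, so it can be triangulated. The sphere $\bS^n$ is $(n-1)$-connected. Working simplex by simplex, we obtain a continuous map $v=(v_0,\dots,v_n)\colon Y_T\to\bS^n$ with $v(\bar x)=-v(x)$.

Lemma \ref{approx} applies to the functions $iv_0,\dots,iv_n$, whose squares add up to $-1$. It gives $u_0,\dots,u_n\in\sO(Y)$ such that
$$g:=-(u_0^2+\dots+u_n^2)$$
satisfies $|g-1|\leq\frac12$ on $Y_T$. By Lemma \ref{sqrt}, Corollary \ref{descent} applies to $\psi=\langle1,-g\rangle$. Thus there are $x,y\in K$ and $c\in D_{F_n}(m_n)$ with $x^2-gy^2=-c$, that is,
$$x^2+(yu_0)^2+\dots+(yu_n)^2+c=0.$$
As $c\neq0$, this is a nontrivial vanishing sum of $n+2+m_n$ squares. Hence $s(K)\leq n+1+m_n$.
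\end{proof}

\subsection{Surfaces over number fields}

For surfaces, we apply Corollary \ref{descent} with a one-dimensional base. Let $\Gamma\subset\P^2_\Q$ be the conic $x^2+y^2+z^2=0$.

\begin{lem}\label{curves}
Let $C$ be a geometrically connected smooth projective curve of genus $\gamma$ over $\R$ with $C(\R)=\varnothing$. Let $d\geq2\gamma+1$ be congruent to $\gamma+1$ modulo $2$. Then the space of real morphisms $C\to\Gamma_\R$ of degree $d$ is nonempty and connected.
\end{lem}

\begin{proof}
Identify $\Gamma(\C)$ with $\P^1(\C)$, on which $G$ acts by $[u:v]\mapsto[-\bar v:\bar u]$. Let $\mathcal P\subset\Pic^d_{C/\R}(\R)$ be the set of classes that do not come from a line bundle on $C$. By \cite[Propositions 2.2 and 3.3]{GH} and the parity of $d$, the set $\mathcal P$ is a connected component of $\Pic^d_{C/\R}(\R)$. Its elements are the line bundles $L$ of degree $d$ on $C_\C$ that carry an antilinear lift $J$ of complex conjugation with $J^2=-1$. Such a lift is unique up to a scalar of modulus $1$.

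The map $f\mapsto f^*\sO_{\P^1}(1)$ sends our space of morphisms to $\mathcal P$. It is open, because the morphism scheme is smooth over $\Pic^d_{C/\R}$ for $d>2\gamma-2$. Its fiber above $L$ consists of the maps $[s:Js]$, where $s\in H^0(C_\C,L)$ does not vanish at a pair of conjugate points.

As $L$ is very ample, vanishing at a given pair imposes $4$ real conditions on $s$, and the pair moves in a family of real dimension $2$. The excluded sections thus have real codimension at least $2$, so the fiber is nonempty and connected. An open surjection onto a connected space with connected fibers has connected source.
\end{proof}

\begin{thm}\label{surfaces}
Every nonreal finitely generated field $K$ of transcendence degree $2$ over $\Q$ has level at most $4$.
\end{thm}

\begin{proof}
Let $X$ be a smooth projective model of $K$ over $\Q$, and let $H$ be very ample on $X$. For $x\in X(\C)$, one has $x\neq\bar x$, and sections of $H^{\otimes3}$ can have arbitrary $1$-jets at $x$ and $\bar x$. Being singular at $x$ therefore imposes $6$ real conditions on a real section, while $x$ moves in a space of real dimension $4$. So the singular real members of $|H^{\otimes3}|$ form a closed semialgebraic subset of codimension at least $2$.

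We can thus choose a pencil in $|H^{\otimes 3}|$, defined over $\Q$ and with finite base locus, whose real members are all smooth. It gives a smooth projective family of curves $\mathcal C\to U$, over an open subset $U\subset B_1$ containing $T^1$. The function field of $\mathcal C$ is $K$. Let $M$ be the $U$-scheme of morphisms from the fibers of $\mathcal C\to U$ to $\Gamma$. Its connected components are quasi-projective.

We claim that $M(\R)\to T^1$ has a continuous section along which $M\to U$ is smooth. It suffices to treat each connected component of $X_\R$ separately.

Suppose that the component is not geometrically connected, so that it is a variety over $\C$. We map it to a fixed complex point of $\Gamma$. Constant maps from connected curves are parametrized by $\Gamma$, so the smoothness condition holds.

Suppose that the component is geometrically connected. Then so are the fibers above $T^1$, being ample divisors. Fix $d$ as in Lemma \ref{curves}. The scheme of morphisms $f$ of degree $d$ is smooth over the base, because $H^1(f^*T_\Gamma)=0$. By Lemma \ref{curves}, its real locus maps to the circle $T^1$ by a submersion with nonempty connected fibers. Such a submersion has a continuous section: choose local sections over finitely many arcs, and splice consecutive ones along a path in a fiber. This proves the claim.

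By Lemma \ref{section}, there are a Nash extension $F'$ of $F_1$ and a morphism $\mathcal C_{F'}\to\Gamma$. Hence $\langle1,1,1,1\rangle$ is isotropic over every factor of $K\otimes_{F_1}F'$. By Corollary \ref{descent}, there is $c\in D_{F_1}(4)$ with $-c\in D_K(4)$. As $D_K(4)$ is a group, it contains $-1$.
\end{proof}

\section{Lower bounds}\label{seclower}

In this section, cohomology has coefficients in $\Z/2$. For a space $S$ with a free action of $G$, we let $\oo\in H^1(S/G)$ be the class of the double cover $S\to S/G$.

\subsection{Real projective spaces as components}

\begin{lem}\label{godeaux}
For $m\geq2$, there is an \'etale double cover $\widetilde W_m\to W_m$ of smooth projective varieties of dimension $m$ over $\Q$ with the following property. A connected component of $\widetilde W_m(\R)$ is diffeomorphic to $\bS^m$, and the covering involution acts on it as the antipodal map.
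\end{lem}

\begin{proof}
Let $\iota(x,y)=(-x,y)$ act on $\P^{2m+1}$, where $x=(x_0,\dots,x_m)$ and $y=(y_0,\dots,y_m)$. The invariant quadrics $q(x)+q'(y)$ form a linear system without base points. So $m+1$ general members cut out a smooth variety of dimension $m$ that misses the two fixed copies of $\P^m$.

In the chart $y_0=1$, the $m+1$ invariant equations
$$y_0y_1=\dots=y_0y_m=0,\qquad x_0^2+\dots+x_m^2=y_0^2$$
define a sphere transversally, and $\iota$ acts on it as the antipodal map. Let $\widetilde W_m$ be defined by general invariant quadrics with rational coefficients that are close to these. By the implicit function theorem, $\widetilde W_m(\R)$ has a component equivariantly diffeomorphic to this sphere. Set $W_m=\widetilde W_m/\iota$.
\end{proof}

\subsection{Nonvanishing of a power of $\oo$}

\begin{prop}\label{omega}
For $j\geq1$, there is a smooth projective variety $X$ of pure dimension $2^j+1$ over $\Q$, with $X(\R)=\varnothing$, such that $\oo^{2^{j+1}}\neq0$ in $H^*(X(\C)/G)$.
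\end{prop}

\begin{proof}
Set $e=2^{j+1}$ and $r=2^j+2$. The variety $W=W_{2^j}\times W_2$ has dimension $r$, and $W(\R)$ has a connected component $\Pi\simeq\P^{2^j}(\R)\times\P^2(\R)$. Embed $W$ in a projective space with coordinates $z_i$. By the Stone--Weierstrass theorem, there is a nonconstant rational function $\phi=h/(\sum z_i^2)^l$ over $\Q$ that is within $\frac12$ of $-1$ on $\Pi$, and within $\frac12$ of $1$ on the rest of $W(\R)$. Its indeterminacy locus has no real point. We resolve it without modifying a neighborhood of $W(\R)$, and get a morphism $\phi\colon W'\to\P^1$ with $W'$ smooth and projective.

Let $\Delta\subset\C$ be a closed disc with center $-1$ and rational radius close to $1$, whose boundary contains no critical value of $\phi$. Let $X$ be the union of the fibers of $\phi$ above the two real points of $\partial\Delta$. It is smooth, of pure dimension $r-1$, and has no real point.

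Remove from $\phi^{-1}(\Delta)\subset W'(\C)$ a small open invariant tubular neighborhood of $\Pi$, and divide by $G$. The normal bundle of $\Pi$ is isomorphic to $T\Pi$, with $G$ acting by $-1$. The result is therefore a compact manifold $\Omega$ of dimension $2r$, with boundary
$$\partial\Omega=\Sigma\sqcup\P(T\Pi),\qquad\text{where }\Sigma=\phi^{-1}(\partial\Delta)/G.$$
The two double covers provided by Lemma \ref{godeaux} are defined over $\R$, so they induce double covers of $\Omega$. Let $\alpha,\beta\in H^1(\Omega)$ be their classes. The points of $\Pi$ lift to real points of these covers. Hence, on $\P(T\Pi)$, the classes $\alpha$ and $\beta$ are the pull-backs of the two standard generators of $H^1(\Pi)$, which we denote by the same letters. On $\P(T\Pi)$, the class $\oo$ is the first Stiefel--Whitney class of the tautological line bundle.

The function $\mathrm{Im}(\phi)$ defines a section of the real line bundle on $\Sigma$ with class $\oo$. This section vanishes transversally along $X(\C)/G$. Using this, then the cobordism $\Omega$, and then the projective bundle formula with $e+1=(r-1)+2^j$, we find
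\begin{equation}\label{integral}
\int_{X(\C)/G}\oo^{e}\alpha\beta=\int_\Sigma\oo^{e+1}\alpha\beta=\int_{\P(T\Pi)}\oo^{e+1}\alpha\beta=\int_\Pi w'_{2^j}\,\alpha\beta,
\end{equation}
where $w'=w(T\Pi)^{-1}$. On $\Pi$, one has
$$w'=(1+\alpha)^{-2^j-1}(1+\beta)^{-3}=(1+\alpha+\dots+\alpha^{2^j-1})(1+\beta).$$
So $w'_{2^j}\,\alpha\beta=\alpha^{2^j}\beta^2$ is the top class of $\Pi$, and \eqref{integral} is nonzero.
\end{proof}

\begin{thm}\label{lower}
If $j\geq1$ and $n>2^j$, then $s_n(k)\geq2^{j+1}$.
\end{thm}

\begin{proof}
A purely transcendental extension does not change the level, so we may assume that $n=2^j+1$. Let $X$ be as in Proposition \ref{omega}, and let $X_0$ be a connected component of $X_\R$ on which $\oo^{2^{j+1}}\neq0$. We argue as in \cite[Proposition 5.1]{BW}.

If $s(\R(X_0))\leq2^j$, then $X_0$ has a rational map to the real anisotropic quadric $Q$ of dimension $2^j-1$. Resolve it by a birational morphism $X_1\to X_0$, with $X_1$ smooth and projective. The class $\oo^{2^{j+1}}$ vanishes on $Q(\C)/G$ for dimension reasons, hence also on $X_1(\C)/G$. But $X_1(\C)/G\to X_0(\C)/G$ is a map of closed connected manifolds of degree $1$ modulo $2$, so it is injective on cohomology. This is a contradiction.

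Hence $s(\R(X_0))\geq2^{j+1}$, which proves the theorem for $k=\R$. The function field of the component of $X$ below $X_0$ is nonreal and is a subfield of $\R(X_0)$. This proves the theorem for $k=\Q$.
\end{proof}

\section{Maximal levels and sums of squares}\label{secmax}

\subsection{Exact values}

\begin{thm}\label{exact}
Let $j\geq1$ and $2^j<n\leq2^{j+1}$. Then $s_n(k)\in\{2^{j+1},2^{j+2}\}$. One has $s_n(\R)=2^{j+1}$ if $3n+1<2^{j+2}$, and $s_n(\Q)=2^{j+1}$ if $3n+3<2^{j+2}$.
\end{thm}

\begin{proof}
Levels are powers of $2$, and $3n+3<2^{j+3}$. All the assertions therefore follow from Theorems \ref{upper} and \ref{lower}.
\end{proof}

This proves Theorem \ref{main}, whose hypotheses imply that $n\leq 2^{j+1}$.

For the low-dimensional cases, we use two classical facts. Let $F$ be a real field, and let $a\in F$ be a sum of $\ell$ squares but not fewer. Then $a+t^2$ is a sum of $\ell+1$ squares in $F(t)$ but not fewer \cite[Chapter IX, Corollary 2.3]{Lam}. Moreover, the level of $F(\sqrt{-a})$ is the largest power of $2$ not exceeding $\ell$ \cite[Chapter XI, Theorem 2.7]{Lam}.

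\begin{thm}\label{low}
One has $s_2(\Q)=4$ and $s_4(\Q)=8$.
\end{thm}

\begin{proof}
The upper bounds come from Theorem \ref{surfaces}, and from the inequality $s_4(\Q)\leq15$ of Theorem \ref{upper}. For the lower bounds, note that $7$ needs $4$ squares in $\Q$. So $a=7+t_1^2+\dots+t_n^2$ needs $n+4$ squares in $F_n$. The field $F_n(\sqrt{-a})$ thus has level $4$ for $n=2$, and level $8$ for $n=4$.
\end{proof}

\begin{rmk}
Theorem \ref{upper} gives $s_n(\R)\leq2^{n-1}$ for all $n\geq4$. In these dimensions, the conclusion of \cite[Theorem 1.7]{BW} therefore holds with no assumption of uniruledness or parity.
\end{rmk}

\subsection{Application to Hilbert's 17th problem over $\Q$}

\begin{cor}\label{pyth}
One has $p(K)\leq7$ for every finitely generated field $K$ of transcendence degree $2$ over $\Q$. Moreover,
$$p(\Q(x,y))\in\{6,7\}\qquad\text{and}\qquad p(\Q(x,y,z))\in\{7,8\}.$$
\end{cor}

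\begin{proof}
If $K$ is nonreal, then $p(K)\leq s(K)+1\leq5$ by Theorem \ref{surfaces}. If $K$ is real and $a\in K^*$ is a sum of squares, then $K(\sqrt{-a})$ has level at most $4$, again by Theorem \ref{surfaces}. So $a$ is a sum of $7$ squares.

Now set $F=\Q(x,y)$. Up to squares, a nonzero sum of squares in $F(z)$ is the product of a sum of squares in $F$ and of monic irreducible polynomials $Q\in F[z]$ such that $L=F[z]/(Q)$ is nonreal. By Theorem \ref{surfaces}, the Pfister form $\langle1,1\rangle^{\otimes3}$ is isotropic over each such $L$. As $Q$ is a norm from $L(z)$, it is a sum of $8$ squares, by \eqref{NP}. Since $p(F)\leq7$ and $D_{F(z)}(8)$ is a group, we get $p(F(z))\leq8$.

The lower bounds are given by $7+x^2+y^2$ and $7+x^2+y^2+z^2$.
\end{proof}

In the proof of Theorem \ref{upper}, we spend $n+1$ squares on the topology of $Y_T$ and about $2n$ further squares on the descent. We do not know whether the same squares could serve both purposes. This leads to the following questions.

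\begin{quests}
Is $s_n(\R)\leq2n$ for all $n\geq1$? Is $p(\Q(x,y))=6$?
\end{quests}

\end{document}
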